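\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{con}[thm]{Conjecture}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Sharp Brunn--Minkowski and small ball inequalities]{Sharp entropic Brunn--Minkowski and small ball inequalities in Gauss space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z$ be a standard Gaussian vector in $\R^n$. For a random vector $X$, let $\sigma(X)\le 1$ be the number $\sigma$ for which $\sigma Z$ and $X$ have the same Gaussian relative entropy. We show that centred strongly log-concave random vectors admit a coupling with
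\[
\sigma\big((1-t)X_0+tX_1\big)\ge(1-t)\sigma(X_0)+t\sigma(X_1).
\]
This is the best possible form of the entropic Brunn--Minkowski inequality of Aishwarya and Li. The same Gaussian model controls every norm once $n$ is replaced by the intrinsic dimension $k=2(\E\|Z\|^2)^2/\var(\|Z\|^2)$. Namely, if the norm is scaled so that $\E\|Z\|^2=k$, then
\[
\E\, e^{-\lambda\|Z\|^2/2}\le(1+\lambda)^{-k/2},\qquad\lambda>0,
\]
with equality only in the Euclidean case. As an application, we prove the small ball conjecture of Lata{\l}a and Oleszkiewicz, together with its endpoint: a symmetric convex set $K$ with inradius $w$ and $\gamma(K)\le\frac12$ satisfies $\gamma(sK)\le(8s)^{w^2}\gamma(K)$ for $s\in[0,1]$.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

Throughout, $\gamma$ is the standard Gaussian measure on $\R^n$, $Z$ is a random vector with law $\gamma$, and $B^n$ is the unit ball of the Euclidean norm $|\cdot|$. For origin-symmetric convex bodies, Eskenazis and Moschidis \cite{EM} proved that
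\begin{equation}\label{eq:EM}
\gamma\big((1-t)K_0+tK_1\big)^{\frac1n}\ge(1-t)\gamma(K_0)^{\frac1n}+t\gamma(K_1)^{\frac1n},\qquad t\in[0,1].
\end{equation}
Shrinking $K_0$ to the origin gives $\gamma(sK)\ge s^n\gamma(K)$ for $s\in[0,1]$. In this sense $K$ behaves as though its dimension were at most $n$. In the other direction, Lata{\l}a and Oleszkiewicz \cite{LO} showed that a symmetric convex set with inradius $w$ and $\gamma(K)\le\frac12$ behaves as though its dimension were at least $w^2/4$:
\begin{equation}\label{eq:LO}
\gamma(sK)\le(2s)^{w^2/4}\gamma(K),\qquad s\in[0,1].
\end{equation}

Both inequalities lose a great deal on their natural test cases, the round cylinders $rB^k\times\R^{n-k}$. Livshyts \cite{Liv} conjectured that these cylinders dictate the optimal form of \eqref{eq:EM}. Define the \emph{Gaussian radius} $R(K)$ by $\gamma(R(K)B^n)=\gamma(K)$. In the range of measures where the relevant cylinder is the ball, her conjecture says that $R$ is concave under Minkowski combinations. As for \eqref{eq:LO}, the cylinder of measure $\frac12$ has $w^2\approx k$, and $\gamma(sK)$ is of order $s^k$ as $s\to0$. The following conjecture asserts that no set does appreciably better.

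\begin{con}[Lata{\l}a--Oleszkiewicz \cite{LO}]\label{con:LO}
For every $\kappa\in(0,1)$ there are constants $C(\kappa)$ and $w_0(\kappa)$ such that every symmetric convex set $K$ with $\gamma(K)\le\frac12$ and inradius $w\ge w_0(\kappa)$ satisfies
\[
\gamma(sK)\le\big(C(\kappa)s\big)^{\kappa w^2}\gamma(K),\qquad s\in[0,1].
\]
\end{con}

We find the sharp entropic inequalities behind both \eqref{eq:EM} and \eqref{eq:LO}, and deduce Conjecture \ref{con:LO}.

\begin{definition}
If $X$ has density $f$ with respect to $\gamma$, its \emph{Gaussian relative entropy} is $D(X\Vert Z)=\int f\log f\dd\gamma$. If it has no density, $D(X\Vert Z)=+\infty$. We call $X$ \emph{strongly log-concave} if $f$ is log-concave, and \emph{centred} if $\E X=0$.
\end{definition}

Entropy is linked to integrals by Donsker--Varadhan duality. For measurable $\phi:\R^n\to[0,\infty]$,
\begin{equation}\label{eq:DV}
-\log\E\,e^{-\phi(Z)}=\min_X\big[D(X\Vert Z)+\E\,\phi(X)\big],
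\end{equation}
and the minimum is attained at $f\propto e^{-\phi}$. In particular, $\gamma(K)\ge e^{-D(X\Vert Z)}$ whenever $X$ takes values in $K$, with equality when $X$ is $Z$ conditioned on $K$.

Aishwarya and Rotem \cite{AR} introduced this route to dimensional Brunn--Minkowski inequalities. Aishwarya and Li \cite{AL} then proved that even strongly log-concave vectors can be coupled so that $X_t=(1-t)X_0+tX_1$ satisfies
\begin{equation}\label{eq:AL}
e^{-\frac1nD(X_t\Vert Z)}\ge(1-t)e^{-\frac1nD(X_0\Vert Z)}+te^{-\frac1nD(X_1\Vert Z)}.
\end{equation}
Their coupling is $(T_0(Z),T_1(Z))$, where $T_i$ is the \emph{Brenier map} from $Z$ to $X_i$, that is, the gradient of a convex function which sends the law of $Z$ to that of $X_i$. They showed that \eqref{eq:AL} is strict unless the two laws coincide. To see how much room is left, we measure entropy against dilates of $Z$.

\begin{definition}
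For $\sigma\in(0,1]$ and $k>0$, put
\[
\delta(\sigma)=\frac{\sigma^2-1}{2}-\log\sigma,\qquad
\Lambda_k(\sigma)=e^{-k\delta(\sigma)}=\Big(\sigma e^{(1-\sigma^2)/2}\Big)^{k}.
\]
The function $\delta$ decreases from $+\infty$ to $0$, and $D(\sigma Z\Vert Z)=n\delta(\sigma)$. The \emph{entropic radius} $\sigma(X)$ of a vector with finite entropy is defined by $D(X\Vert Z)=n\delta(\sigma(X))$. For a set of positive measure, $\sigma(K)$ is defined by $\gamma(K)=\Lambda_n(\sigma(K))$.
\end{definition}

Our first main result is the entropic counterpart of the concavity of the Gaussian radius.

\begin{thm}\label{thm:BM}
Let $X_0,X_1$ be centred strongly log-concave random vectors in $\R^n$, coupled through their Brenier maps from $Z$. Then
\begin{equation}\label{eq:BM}
\sigma\big((1-t)X_0+tX_1\big)\ge(1-t)\sigma(X_0)+t\sigma(X_1),\qquad t\in[0,1].
\end{equation}
For $t\in(0,1)$, equality holds if and only if $X_0$ and $X_1$ have the same law, or both have the law of a multiple of $Z$.
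\end{thm}

\begin{rem}
Since $e^{-\frac1nD(X\Vert Z)}=\Lambda_1(\sigma(X))$ and $\Lambda_1$ is increasing and strictly concave, \eqref{eq:BM} strengthens \eqref{eq:AL}. No better bound in terms of the two entropies is possible, whatever the coupling. Indeed, if $X_i$ has the law of $\sigma_iZ$ and $\sigma_t=(1-t)\sigma_0+t\sigma_1$, then every coupling has $\E|X_t|^2\le n\sigma_t^2$, which forces $\sigma(X_t)\le\sigma_t$.
\end{rem}

\begin{cor}\label{cor:BM}
Let $K_0,K_1\subseteq\R^n$ be convex sets of positive measure with $\int_{K_i}x\dd\gamma=0$, and let $K_t=(1-t)K_0+tK_1$. Then $\sigma(K_t)\ge(1-t)\sigma(K_0)+t\sigma(K_1)$. If moreover $\gamma(K_0),\gamma(K_1)\le\frac12$, then
\begin{equation}\label{eq:radius}
R(K_t)\ge(1-t)R(K_0)+tR(K_1)-6 .
\end{equation}
\end{cor}

The radii $R(K_0),R(K_1)$ in \eqref{eq:radius} range up to about $\sqrt n$, while the error is an absolute constant. We are not able to remove this constant, so Livshyts' conjecture itself is not proved here.

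We turn to lower bounds on the dimension. Here the same profile appears, with $n$ replaced by a parameter of the norm.

\begin{definition}
For a non-zero seminorm $\|\cdot\|$ on $\R^n$, put $m=(\E\|Z\|^2)^{1/2}$ and $b=\max_{|x|=1}\|x\|$. Its \emph{intrinsic dimension} is
\[
k=\frac{2m^4}{\var(\|Z\|^2)} .
\]
We write $\chi_k^2$ for a gamma variable with $\E e^{-\lambda\chi_k^2/2}=(1+\lambda)^{-k/2}$.
\end{definition}

Thus $k$ is the number of degrees of freedom for which $\frac{k}{m^2}\|Z\|^2$ and $\chi_k^2$ have the same mean and variance. If $\|x\|=|\Pi x|$ for an orthogonal projection $\Pi$, then $k$ is the rank of $\Pi$. Our second main result has an entropic and a functional form.

\begin{thm}\label{thm:ball}
Let $\|\cdot\|$ be a non-zero seminorm on $\R^n$.
\begin{enumerate}
\item If $X$ is any random vector with $\E\|X\|^2\le\sigma^2m^2$ for some $\sigma\in(0,1]$, then $D(X\Vert Z)\ge k\,\delta(\sigma)$.
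\item For every $\lambda>0$,
\begin{equation}\label{eq:laplace}
\E\exp\Big(-\frac{\lambda}{2}\cdot\frac{k\|Z\|^2}{m^2}\Big)\le(1+\lambda)^{-k/2}.
\end{equation}
Equality holds for some $\lambda>0$ if and only if $\|x\|=c|\Pi x|$ for an orthogonal projection $\Pi$ and some $c>0$.
\end{enumerate}
Moreover, $k\ge m^2/b^2$, and both inequalities remain true if $k$ is replaced by any smaller positive number.
\end{thm}

The number $m^2/b^2$ is the usual Dvoretzky dimension. Theorem \ref{thm:ball} therefore gives small ball and Kahane--Khintchine inequalities, in terms of either parameter, with no unspecified constants.

\begin{cor}\label{cor:moments}
For every non-zero seminorm and every $\sigma\in(0,1]$,
\begin{equation}\label{eq:chernoff}
\prob\{\|Z\|\le\sigma m\}\le\Big(\sigma e^{(1-\sigma^2)/2}\Big)^{k}.
\end{equation}
Furthermore, for every non-zero $p\in(-k,2)$,
\begin{equation}\label{eq:moments}
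\frac{(\E\|Z\|^p)^{1/p}}{(\E\|Z\|^2)^{1/2}}\ge\frac{(\E\chi_k^p)^{1/p}}{(\E\chi_k^2)^{1/2}} .
\end{equation}
\end{cor}

Inequality \eqref{eq:chernoff} is exactly the Chernoff bound for the Euclidean norm on $\R^k$, so its exponential rate is optimal for each fixed $\sigma$ as $k\to\infty$. Inequality \eqref{eq:moments} is an equality whenever the unit ball is a round cylinder.

\begin{cor}\label{cor:LO}
Let $K\subseteq\R^n$ be a symmetric convex set with inradius $w>0$ and $\gamma(K)\le\frac12$. Then
\[
\gamma(sK)\le(8s)^{w^2}\gamma(K),\qquad s\in[0,1].
\]
In particular, Conjecture \ref{con:LO} holds, even for $\kappa=1$ and with no restriction on $w$.
\end{cor}

The cylinders show that no $\kappa>1$ is possible.

\subsection{Related work}
The logarithmic Brunn--Minkowski inequality was recently announced in \cite{OAI}. By \cite{Sar,LMNZ}, it extends \eqref{eq:EM} to all even log-concave measures, with the same exponent $\frac1n$. We do not use it. Han and Zhu \cite{HZ} answered the question of \cite{AR} on the Poincar\'e constant along the optimal coupling, and deduced a Gaussian Brunn--Minkowski inequality involving barycentres. Milman, Nakamura and Tsuji \cite{MNT} and Ammari \cite{Am} found sharp constants in Brunn--Minkowski inequalities for centred convex sets and possibly different Gaussian measures. These are the closest results to the first part of Corollary \ref{cor:BM}, and the Gaussian extremisers in Theorem \ref{thm:BM} are in their spirit.

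The coupling in Theorem \ref{thm:BM} is taken from \cite{AL}, as is the joint use of Caffarelli's theorem and the Gaussian Poincar\'e inequality. Subtracting a multiple of the position vector before applying Poincar\'e goes back to \cite{EM}. The new step is to compare $X_t$ with the dilate of $Z$ that has the same entropy.

Small ball bounds of the form $\sigma^{ck}$ with a small absolute constant $c$ follow from \eqref{eq:LO}. They were developed by Klartag and Vershynin \cite{KV}. Paouris and Valettas \cite{PV} discovered that the variance can replace the Lipschitz constant, and Chen \cite{Chen} proved a convexity property of the logarithmic moment generating function which gives sub-Gaussian lower deviations in terms of the variance. To our knowledge, neither \eqref{eq:laplace} nor a proof of Conjecture \ref{con:LO} has appeared before. Our argument starts from the Brenier map formula for entropy, as in \cite{Tal,CE}. It also uses the fact that the Ornstein--Uhlenbeck semigroup preserves convexity, as in the correlation inequalities of Hu and Harg\'e \cite{Hu,Har}.

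\subsection{Organisation of the paper}
Section \ref{sec:prelim} expresses entropy and its derivatives through transport maps, and constructs the vector field needed for Theorem \ref{thm:ball}. Section \ref{sec:proofs} contains the proofs of the two theorems, each followed by its corollaries.

\section{Preliminaries}\label{sec:prelim}

\begin{notation}
Functions and vector fields inside an expectation are evaluated at $Z$. For matrices, $\ip{A}{A'}=\tr(A^{\mathsf T}A')$ and $|A|$ is the Hilbert--Schmidt norm. We write $\vartheta(x)=x-1-\log x\ge0$, and apply $\vartheta$ to positive definite matrices through their eigenvalues.
\end{notation}

For a vector field $y$ in the Sobolev space $W^{1,2}(\gamma)$, Gaussian integration by parts and the Gaussian Poincar\'e inequality read
\begin{equation}\label{eq:gauss}
\E\ip{Z}{y}=\E\tr\nabla y,\qquad \E|y-\E y|^2\le\E|\nabla y|^2 .
\end{equation}
Caffarelli's contraction theorem \cite{Caf} states that the Brenier map from $Z$ to a strongly log-concave vector is $1$-Lipschitz. Let $\mathcal C$ be the class of $1$-Lipschitz gradients $T$ of convex functions such that $\E|\log\det\nabla T|<\infty$. For $T\in\mathcal C$, the matrix $\nabla T$ is symmetric and $0<\nabla T\le I$ almost everywhere. The class $\mathcal C$ is convex, because $\log\det$ is concave.

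\begin{prop}\label{prop:entropy}
The Brenier map from $Z$ to any strongly log-concave vector belongs to $\mathcal C$. For every $T\in\mathcal C$,
\begin{equation}\label{eq:entropy}
D(T(Z)\Vert Z)=\E\Big[-\log\det\nabla T+\tfrac12|T|^2\Big]-\frac n2
=\E\Big[\tr\vartheta(\nabla T)+\tfrac12|T-Z|^2\Big].
\end{equation}
\end{prop}

\begin{proof}
Let $T$ be a $1$-Lipschitz gradient of a convex function, with $\det\nabla T>0$ almost everywhere. The fibres of $T$ are convex, so $T$ is injective on the set where it has an invertible derivative. By the area formula, $T(Z)$ has a density $f$ with respect to $\gamma$, and
\[
f(T(z))\,e^{-|T(z)|^2/2}\det\nabla T(z)=e^{-|z|^2/2}\quad\text{for almost every }z .
\]
Taking logarithms and expectations gives the first equality in \eqref{eq:entropy}, with values in $[0,\infty]$. The second follows from \eqref{eq:gauss}.

Now let $T$ be the Brenier map to a strongly log-concave vector $X$. It is $1$-Lipschitz by Caffarelli's theorem. It maps $\{\det\nabla T=0\}$ to a null set, and $X$ has a density, so $\det\nabla T>0$ almost everywhere. Since $D(X\Vert Z)<\infty$, the formula just proved shows that $T\in\mathcal C$.
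\end{proof}

\begin{prop}\label{prop:derivatives}
Let $T_0,T_1\in\mathcal C$, $v=T_1-T_0$, $T_t=T_0+tv$ and $J_t=\nabla T_t$. The function $D(t)=D(T_t(Z)\Vert Z)$ is continuous on $[0,1]$ and smooth on $(0,1)$. With $M=J_t^{-1/2}\,\nabla v\,J_t^{-1/2}$,
\[
D'(t)=\E\big[-\tr M+\ip{T_t}{v}\big],\qquad D''(t)=\E\big[|M|^2+|v|^2\big].
\]
\end{prop}

\begin{proof}
We have $\nabla v=(J_t-J_0)/t=(J_1-J_t)/(1-t)$, so the eigenvalues of $M$ lie in $[-\frac1{1-t},\frac1t]$. We may therefore differentiate \eqref{eq:entropy} under the expectation any number of times. Continuity at the endpoints follows by dominated convergence, since $0\le-\log\det J_t\le-\log\det J_0-\log\det J_1$.
\end{proof}

Finally, recall the Hermite decomposition $\phi=\sum_{j\ge0}\phi_j$ of a function $\phi\in W^{1,2}(\gamma)$. Put $v_j=\E\phi_j^2$. The components of $\nabla\phi_j$ lie in the Hermite space of degree $j-1$, and
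\begin{equation}\label{eq:hermite}
\E|\nabla\phi_j|^2=jv_j,\qquad\E|\nabla^2\phi_j|^2=j(j-1)v_j .
\end{equation}
If $\phi$ is even, then $\phi_1=0$ and $\var\phi=\sum_{j\ge2}v_j$.

\begin{prop}\label{prop:resolvent}
Let $\phi\in W^{1,2}(\gamma)$ be even and convex, and let $\sigma,\eta>0$. The vector field
\[
\xi=\eta\sum_{j\ge2}\frac{\nabla\phi_j}{j-1+\sigma}
\]
belongs to $W^{1,2}(\gamma)$, and $\nabla\xi$ is symmetric and positive semidefinite almost everywhere. For every vector field $T\in W^{1,2}(\gamma)$,
\begin{equation}\label{eq:resolvent}
\eta\,\E\ip{\nabla\phi}{T}=\sigma\,\E\ip{\xi}{T}+\E\ip{\nabla\xi}{\nabla T}.
\end{equation}
\end{prop}

\begin{proof}
Membership in $W^{1,2}(\gamma)$ follows from \eqref{eq:hermite}. Identity \eqref{eq:resolvent} follows by summing the relations $\E\ip{\nabla^2\phi_j}{\nabla T}=(j-1)\E\ip{\nabla\phi_j}{T}$.

Let $P_s\phi(x)=\E\,\phi(e^{-s}x+\sqrt{1-e^{-2s}}\,Z)$ be the Ornstein--Uhlenbeck semigroup. Since $P_s\phi_j=e^{-js}\phi_j$, we have
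\[
\xi=\eta\int_0^\infty e^{(1-\sigma)s}\,\nabla P_s\phi\dd s
\]
in $L^2(\gamma)$. Each $P_s\phi$ is convex, so the distributional derivative of $\xi$ is symmetric and positive semidefinite.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:BM}]
Let $T_0,T_1\in\mathcal C$ be the two Brenier maps, and keep the notation of Proposition \ref{prop:derivatives}. Both maps have mean zero. We may assume $T_0\ne T_1$, so that $D''>0$ on $(0,1)$. We also have $D>0$ on $(0,1)$. Otherwise \eqref{eq:entropy} would give $J_t=I$ for some $t\in(0,1)$, hence $J_0=J_1=I$ and $T_0=T_1$.

Thus $D(t)=n\delta(\sigma(t))$, where $\sigma(t)$ is continuous on $[0,1]$, and is smooth with values in $(0,1)$ on the open interval. We must show that $\sigma''\le0$. Since $D''=n\delta''(\sigma)\sigma'^2+n\delta'(\sigma)\sigma''$ and $\delta'<0$, this is equivalent to
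\begin{equation}\label{eq:local}
\frac{D'^2}{D''}\le\frac{n\,\delta'(\sigma)^2}{\delta''(\sigma)}=\frac{n(1-\sigma^2)^2}{1+\sigma^2}.
\end{equation}
Fix $t\in(0,1)$, drop it from the notation, and put
\[
U=T-\sigma Z,\qquad H=J-\sigma I,\qquad S=\E|T|^2-n\sigma^2 .
\]

\emph{Step 1: the excess second moment controls the distance to $\sigma Z$.}
By \eqref{eq:entropy}, the relation $D=n\delta(\sigma)$ says that $-\E\log\det J+n\log\sigma=-S/2$. Hence
\[
2\sigma^2\,\E\tr\vartheta(J/\sigma)=2\sigma\,\E\tr J-2n\sigma^2-\sigma^2S .
\]
By \eqref{eq:gauss}, $\E|U|^2=S+2n\sigma^2-2\sigma\,\E\tr J$. Adding these two identities gives
\[
(1-\sigma^2)S=2\sigma^2\,\E\tr\vartheta(J/\sigma)+\E|U|^2 .
\]
Every eigenvalue $x$ of $J$ lies in $(0,1]$, so
\[
\vartheta(x/\sigma)=\int_\sigma^x\frac{s-\sigma}{\sigma s}\dd s\ge\frac{(x-\sigma)^2}{2\sigma}.
\]
Therefore
\begin{equation}\label{eq:step1}
(1-\sigma^2)S\ge\sigma\,\E|H|^2+\E|U|^2 .
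\end{equation}

\emph{Step 2: splitting the velocity.} Put
\[
a=\frac{1-\sigma^2}{1+\sigma^2},\qquad\rho=\frac{3+\sigma^2}{(1+\sigma^2)^2},\qquad c=-\frac{D'}{D''},
\]
and write $cv=aT+y$. With $Y=J^{-1/2}\,\nabla y\,J^{-1/2}$, we have $cM=aI+Y$. Proposition \ref{prop:derivatives} gives
\begin{align*}
-\frac{D'^2}{D''}=c^2D''+2cD'={}&n(a^2-2a)+(a^2+2a)(n\sigma^2+S)\\
&+\E\Big[|Y|^2+|y|^2+2(a-1)\tr Y+2(a+1)\ip{T}{y}\Big].
\end{align*}
Now $a-1=-\sigma^2(a+1)$ and $a^2+2a=\rho(1-\sigma^2)$. Also $\E\ip{Z}{y}=\E\tr\nabla y=\E\ip{J}{Y}$ by \eqref{eq:gauss}. Substituting these, we find
\begin{equation}\label{eq:step2}
-\frac{D'^2}{D''}=-\frac{n(1-\sigma^2)^2}{1+\sigma^2}+\rho(1-\sigma^2)S+\mathcal R,
\end{equation}
where
\[
\mathcal R=\E\Big[|Y|^2+|y|^2+2(a+1)\big(\sigma\ip{H}{Y}+\ip{U}{y}\big)\Big].
\]

\emph{Step 3: the remainder.} The field $y$ has mean zero, and $|\nabla y|=|J^{1/2}YJ^{1/2}|\le|Y|$ because $0<J\le I$. The Poincar\'e inequality thus gives $\E|y|^2\le\E|Y|^2$. Let $\theta=(1-\sigma^2)/(3+\sigma^2)$, which lies in $(0,1)$. Then
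\[
\E\big[|Y|^2+|y|^2\big]\ge\E\big[(1-\theta)|Y|^2+(1+\theta)|y|^2\big].
\]
Completing the squares in $Y$ and in $y$ yields
\[
\mathcal R\ge-(a+1)^2\Big(\frac{\sigma^2\,\E|H|^2}{1-\theta}+\frac{\E|U|^2}{1+\theta}\Big)
=-\rho\Big(\frac{2\sigma^2}{1+\sigma^2}\,\E|H|^2+\E|U|^2\Big).
\]
Inserting this bound and \eqref{eq:step1} into \eqref{eq:step2}, we obtain
\begin{equation}\label{eq:final}
\frac{D'^2}{D''}\le\frac{n(1-\sigma^2)^2}{1+\sigma^2}-\rho\,\frac{\sigma(1-\sigma)^2}{1+\sigma^2}\,\E|H|^2 .
\end{equation}
This proves \eqref{eq:local}, and with it \eqref{eq:BM}.

\emph{Equality.} Suppose that equality holds in \eqref{eq:BM} for some $t\in(0,1)$. Then the concave function $\sigma(\cdot)$ is affine, so \eqref{eq:local} is an equality on $(0,1)$. By \eqref{eq:final}, $J_t=\sigma(t)I$ almost everywhere. Since $T_t$ has mean zero, $T_t(z)=\sigma(t)z$ for every $t\in(0,1)$, and by continuity also for $t=0,1$. The converse is immediate.
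\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:BM}]
Let $X_i$ be $Z$ conditioned on $K_i$. It is centred and strongly log-concave, and $\sigma(X_i)=\sigma(K_i)$. Since $X_t\in K_t$ almost surely, \eqref{eq:DV} gives $\sigma(K_t)\ge\sigma(X_t)$. The first claim now follows from Theorem \ref{thm:BM}.

For \eqref{eq:radius}, it suffices to show that
\[
R(K)\ge\sqrt n\,\sigma(K)\ \text{ always},\qquad R(K)\le\sqrt n\,\sigma(K)+6\ \text{ if }\gamma(K)\le\tfrac12 .
\]
Write $\sigma=\sigma(K)$. The first bound is the Chernoff estimate $\gamma(\sigma\sqrt nB^n)\le\Lambda_n(\sigma)$.

For the second, write $\gamma(K)=e^{-u^2/2}$. Then $u^2=2n\delta(\sigma)\ge n(1-\sigma^2)^2/2$. Consider the shell
\[
A=\big\{x:\ \big||x|^2-n\sigma^2\big|\le2\sigma^2\sqrt{2n}\big\}\subseteq(\sigma\sqrt n+\sqrt2)B^n .
\]
Chebyshev's inequality gives $\prob\{\sigma Z\in A\}\ge\frac34$. On $A$, the logarithm of the density of $\sigma Z$ with respect to $\gamma$ is at most
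\[
n\delta(\sigma)+(1-\sigma^2)\sqrt{2n}\le\tfrac12u^2+2u .
\]
Hence $\gamma(A)\ge\frac12e^{-(u+2)^2/2}\ge\Phi(-u-2)$, where $\Phi$ is the standard normal distribution function.

The Gaussian isoperimetric inequality \cite{Bor} states that $\gamma(A+rB^n)\ge\Phi(\Phi^{-1}(\gamma(A))+r)$. With $r=4$ it gives $\gamma((\sigma\sqrt n+6)B^n)\ge\Phi(2-u)$. If $u\le2$, the right side is at least $\frac12$. If $u>2$, it is at least $(2\pi)^{-1/2}e^{-(u-1)^2/2}\ge e^{-u^2/2}$. In both cases it is at least $\gamma(K)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
The statement is invariant under scaling of the seminorm, so we may assume $m^2=k$. Put $\phi(x)=\|x\|^2/2$. This function is even, convex and $2$-homogeneous, and it lies in $W^{1,2}(\gamma)$. The normalisation means that
\begin{equation}\label{eq:normalisation}
\E\phi=\frac k2,\qquad\sum_{j\ge2}v_j=\var\phi=\frac k2 .
\end{equation}
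Since $|\nabla\phi(x)|\le b\|x\|$, \eqref{eq:hermite} gives $k=2\var\phi\le\E|\nabla\phi|^2\le b^2m^2$. As $m^2=k$, this says that $b\ge1$, that is, $k\ge m^2/b^2$.

We first prove \eqref{eq:laplace}. Fix $\lambda>0$ and put
\[
\sigma=(1+\lambda)^{-1/2},\qquad\tau=\frac1\sigma-1,\qquad\eta=\lambda\sigma=(1+\sigma)\tau .
\]
Let $X$ have density proportional to $e^{-\lambda\phi}$ with respect to $\gamma$. It is strongly log-concave, so its Brenier map $T$ belongs to $\mathcal C$. Let $\xi$ be the field of Proposition \ref{prop:resolvent} for these $\phi$, $\sigma$ and $\eta$.

\emph{Step 1: eliminating $T$.} At every point $z$ where $\phi$ is differentiable, $\ip{\nabla\phi(z)}{x}\le\|z\|\|x\|$ for all $x$. Hence
\[
\eta\ip{\nabla\phi(z)}{x}\le\lambda\sigma^2\phi(z)+\lambda\phi(x).
\]
Since $\lambda\sigma^2=1-\sigma^2$, the equality case of \eqref{eq:DV} gives
\begin{equation}\label{eq:start}
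-\log\E e^{-\lambda\phi}=D(X\Vert Z)+\lambda\,\E\phi(T)\ge D(X\Vert Z)+\eta\,\E\ip{\nabla\phi}{T}-\frac k2(1-\sigma^2).
\end{equation}
Write $J=\nabla T$. By \eqref{eq:entropy} and \eqref{eq:resolvent},
\begin{align*}
D(X\Vert Z)+\eta\,\E\ip{\nabla\phi}{T}={}&\E\big[\ip{I+\nabla\xi}{J}-n-\log\det J\big]\\
&+\E\big[\tfrac12|T-Z|^2+\sigma\ip{\xi}{T}\big].
\end{align*}
For positive definite matrices $A$ and $J$, we have $\ip{A}{J}-n-\log\det J\ge\log\det A$. We apply this with $A=I+\nabla\xi$ in the first bracket, and minimise over the value of $T$ in the second. This gives
\begin{equation}\label{eq:dual}
D(X\Vert Z)+\eta\,\E\ip{\nabla\phi}{T}\ge\E\log\det(I+\nabla\xi)+\sigma\,\E\ip{\xi}{Z}-\frac{\sigma^2}2\,\E|\xi|^2 .
\end{equation}
Next, apply \eqref{eq:resolvent} to the identity map. Using \eqref{eq:gauss} and Euler's relation $\ip{\nabla\phi(z)}{z}=2\phi(z)$, we get
\begin{equation}\label{eq:trace}
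\E\ip{\xi}{Z}=\E\tr\nabla\xi=\frac{\eta k}{1+\sigma}=\tau k .
\end{equation}

\emph{Step 2: the determinant.} The function
\[
\ell(x)=\frac{\log(1+x)}{x}=\int_0^1\frac{\dd s}{1+sx}
\]
is strictly convex on $[0,\infty)$. Let $\beta=-\ell'(\tau)>0$. Chebyshev's integral inequality, for one increasing and one decreasing factor, gives
\begin{equation}\label{eq:beta}
\beta=\int_0^1\frac{s\dd s}{(1+s\tau)^2}\le\frac12\int_0^1\frac{\dd s}{(1+s\tau)^2}=\frac\sigma2 .
\end{equation}
Bounding $\ell$ from below by its tangent at $\tau$, we have
\begin{equation}\label{eq:tangent}
\log(1+x)\ge\big(\ell(\tau)+\beta\tau\big)x-\beta x^2,\qquad x\ge0,
\end{equation}
with equality only at $x=0$ and $x=\tau$. The eigenvalues of $\nabla\xi$ are non-negative, and this is where the convexity of $\phi$ is essential. So \eqref{eq:tangent} and \eqref{eq:trace} yield
\begin{equation}\label{eq:det}
\E\log\det(I+\nabla\xi)\ge k\log\frac1\sigma+\beta\tau^2k-\beta\,\E|\nabla\xi|^2 .
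\end{equation}

\emph{Step 3: the quadratic terms.} For $j\ge2$, put
\[
r_j=\frac{j-1+\sigma}{1+\sigma}=1+\frac{j-2}{1+\sigma}.
\]
Then $\xi=\tau\sum_{j\ge2}\nabla\phi_j/r_j$, and \eqref{eq:hermite} gives
\[
\beta\,\E|\nabla\xi|^2+\frac{\sigma^2}2\,\E|\xi|^2=\tau^2\sum_{j\ge2}\frac{j}{2}\cdot\frac{2\beta(j-1)+\sigma^2}{r_j^2}\,v_j .
\]
We have $j/2\le r_j$, with strict inequality for $j>2$, because $\sigma<1$. By \eqref{eq:beta}, we also have
\[
\frac{2\beta(j-1)+\sigma^2}{2\beta+\sigma^2}=1+\frac{j-2}{1+\sigma^2/(2\beta)}\le r_j .
\]
Together with \eqref{eq:normalisation}, these two bounds give
\begin{equation}\label{eq:quadratic}
\beta\,\E|\nabla\xi|^2+\frac{\sigma^2}2\,\E|\xi|^2\le\Big(\beta+\frac{\sigma^2}2\Big)\tau^2k,
\end{equation}
with equality only if $v_j=0$ for all $j>2$.

We now combine \eqref{eq:dual}, \eqref{eq:trace}, \eqref{eq:det} and \eqref{eq:quadratic}. Since $\sigma\tau=1-\sigma$,
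\[
D(X\Vert Z)+\eta\,\E\ip{\nabla\phi}{T}\ge k\Big(\log\frac1\sigma+(1-\sigma)-\frac{(1-\sigma)^2}2\Big)
=k\log\frac1\sigma+\frac k2(1-\sigma^2).
\]
By \eqref{eq:start}, $-\log\E e^{-\lambda\phi}\ge k\log\frac1\sigma=\frac k2\log(1+\lambda)$. This is \eqref{eq:laplace}.

\emph{Equality.} Equality in \eqref{eq:laplace} forces equality in \eqref{eq:quadratic}, so $\phi$ is a polynomial of degree two. By homogeneity, $\phi(x)=\frac12\ip{\Pi x}{x}$ for a positive semidefinite matrix $\Pi$, and then $\nabla\xi=\tau\Pi$. Equality in \eqref{eq:det} forces every eigenvalue of $\Pi$ to be $0$ or $1$. Conversely, for such a seminorm $\|Z\|^2$ has the law of $\chi_k^2$.

\emph{The entropic form.} Let $X$ be any random vector with $\E\phi(X)\le\sigma^2k/2$. The case $\sigma=1$ is trivial. For $\sigma<1$, take $\lambda=\sigma^{-2}-1$ in \eqref{eq:DV} and \eqref{eq:laplace}:
\[
D(X\Vert Z)\ge\frac k2\log(1+\lambda)-\frac{\lambda\sigma^2k}2=k\,\delta(\sigma).
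\]

Finally, we check that $k$ may be decreased. This is clear for the entropic form. Inequality \eqref{eq:laplace} says that $\E e^{-s\|Z\|^2/(2m^2)}\le(1+s/k)^{-k/2}$ for all $s>0$, and the right side is decreasing in $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:moments}]
For \eqref{eq:chernoff}, apply Theorem \ref{thm:ball}(1) to $Z$ conditioned on $\{\|Z\|\le\sigma m\}$. For \eqref{eq:moments}, normalise so that $m^2=k$. There are positive constants $c_p$ such that, for all $x\ge0$,
\begin{align*}
x^p&=c_p\int_0^\infty e^{-\lambda x^2/2}\,\lambda^{-p/2-1}\dd\lambda&&\text{if }p<0,\\
x^p&=c_p\int_0^\infty\big(1-e^{-\lambda x^2/2}\big)\lambda^{-p/2-1}\dd\lambda&&\text{if }0<p<2 .
\end{align*}
Integrating \eqref{eq:laplace} accordingly gives $\E\|Z\|^p\le\E\chi_k^p$ in the first case and $\E\|Z\|^p\ge\E\chi_k^p$ in the second.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:LO}]
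We may assume that $K$ is closed and that $0<s<\frac18$. Choose $a\ge1$ so that $L=aK$ has measure $\frac12$, and let $\|\cdot\|$ be the seminorm whose unit ball is $L$. The inradius of $L$ is $r=aw\ge w$, and $b=1/r$.

The median of $\|Z\|$ equals $1$. By Kwapie\'n's theorem \cite{Kw}, the median of a convex function of $Z$ does not exceed its mean. Hence $m\ge1$ and $k\ge m^2/b^2\ge r^2$. By \eqref{eq:chernoff},
\[
\gamma(sL)\le\prob\{\|Z\|\le sm\}\le\Lambda_k(s)\le\Lambda_{r^2}(s)\le(\sqrt e\,s)^{r^2}.
\]

The (B)-theorem of Cordero-Erausquin, Fradelizi and Maurey \cite{CFM} states that $u\mapsto\log\gamma(e^uK)$ is concave for symmetric convex $K$. Since $a\ge1$, it gives
\[
\frac{\gamma(sK)}{\gamma(K)}\le\frac{\gamma(sL)}{\gamma(L)}\le2(\sqrt e\,s)^{r^2}.
\]
The set $L$ lies in a slab of half-width $r$, so $\Phi(r)\ge\frac34$ and $r^2>0.45$. Therefore $2\le(8/\sqrt e)^{r^2}$. The ratio above is thus at most $(8s)^{r^2}\le(8s)^{w^2}$.
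\end{proof}

\end{document}
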